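# On lower bounds for nodal sets of parabolic equations

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study real solutions of $u_t-\operatorname{div}(A\nabla u)=w\cdot\nabla u+vu$ on a closed manifold. In $x$, the matrix $A$ is Lipschitz and $v,w$ are bounded; in $t$, all three are of Gevrey class $s<2$. We prove that, outside a small set of times, the zero set of $u(\cdot,t)$ in any given open set has measure at least a constant times the square root of the Dirichlet quotient. This is a parabolic form of the lower bound in Yau's conjecture. It follows that the size of the zero set controls the order of vanishing and the pointwise in time observability constant, and that a version of Sturm's theorem holds in every dimension. The lower bound fails for $s=2$.

## CONTENTS

1. Introduction
2. The main results
3. A local lower bound at a fixed time
4. Proof of the lower bound for the nodal set
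5. Doubling property and the Sturm type theorem
6. The case $s=2$

## 1. Introduction

This paper concerns the zero set $Z_t=\{x\in\Omega:u(x,t)=0\}$ of a real solution of

$$u_t-\operatorname{div}(A(x,t)\nabla u)=w(x,t)\cdot\nabla u+v(x,t)u,\qquad (x,t)\in\Omega\times(0,T], \tag{1.1}$$

where $\Omega$ is a torus or another closed manifold of dimension $n\ge2$. We compare its size with the Dirichlet quotient $q_D(t)=\|\nabla u(t)\|_{L^2}^2/\|u(t)\|_{L^2}^2$. The main estimate is

$$\mathcal H^{n-1}(Z_t\cap U)\ge c\sqrt{q_D(t)}. \tag{1.2}$$

It holds for any nonempty open set $U$, outside a set of times whose measure tends to zero as the quotient grows.

Quantitative uniqueness usually runs in the opposite direction. A bound on $q_D$ gives a bound on the order of vanishing and an observability estimate at a fixed time. Kukavica and Le [KL] proved this for $v$ and $w$ in Lebesgue spaces, building on [P, CK]; see also [EFV, ABG]. Such estimates lead to upper bounds for the zero set [Li, HL, Ku, HJ, HKM].

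For $n=1$, Sturm [Stu] also bounded the number of zeros from below by the lowest frequency present, and this number does not increase in time [An1]. For $n\ge2$, Huang and Jiang [HJ] showed that $\mathcal H^{n-1}(Z_t)$ may increase, and proved monotonicity of the dimension of $Z_t$ instead.

When $u=e^{-\lambda t}\varphi$ with $\varphi$ a Laplace eigenfunction, (1.2) is the lower bound in Yau's conjecture. It is due to Donnelly and Fefferman [DF] for analytic metrics and to Logunov [Lo] for smooth ones. The local bound for harmonic functions was sharpened in [LPS] and by Wang [W], who also gave another proof of Nadirashvili's conjecture. For sums of eigenfunctions, see the lower bounds of Steinerberger [St], which depend on ratios of norms, and the density result of Decio [De]. We are not aware of an earlier lower bound of the sharp order for parabolic equations with $n\ge2$.

In this paper we prove (1.2) when the coefficients are of Gevrey class $s<2$ in time (Theorem 2.1). This covers every autonomous equation with Lipschitz $A$ and bounded $v,w$, so it contains Logunov's lower bound. In this class, the usual hypothesis on $q_D$ can therefore be replaced by one on the zero set, with the optimal dependence (Theorem 2.2). Moreover, the size of $Z_t$ is bounded in terms of its average over an earlier time interval (Theorem 2.3), which is a substitute for Sturm's monotonicity.

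We do not cover coefficients that are only measurable in time, as in [KL]. Theorem 2.1 is already false for $s=2$ (Theorem 2.4). We do not know whether its time-averaged consequences remain true for rougher coefficients.

The proof has three ingredients. First, for most times, dividing $u$ by an exponential leaves a function that varies slowly on the time scale $1/q_D$. Second, a weak type estimate for logarithmic derivatives of polynomials transfers this slowness to individual small balls, even where $u$ is exponentially small. The failures are recorded by a measure whose mass is $o(\sqrt{q_D})$. Third, we prove a local lower bound at a fixed time that tolerates such a defect measure. As in [Lo], we select an extremal ball and follow the growth of $u$ along thin tubes. In place of the combinatorial arguments of [Lo], we use a rigidity lemma for the limit of normalized logarithms.

The results are stated in Section 2. Section 3 contains the local bound, and Section 4 the proof of Theorem 2.1. The consequences are derived in Section 5, and the counterexample is in Section 6.

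## 2. The main results

Let $\Omega$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$. The coefficients in (1.1) are real, and $A$ is symmetric with $A\ge M^{-1}$. They are smooth in $t$ with respect to the norms below, and

$$\|\partial_t^jA(t)\|_{W^{1,\infty}}+\|\partial_t^jw(t)\|_{L^\infty}+\|\partial_t^jv(t)\|_{L^\infty}\le M^{j+1}j!^s,\qquad j\ge0,\quad t\in[0,T]. \tag{2.1}$$

Let $u\in C([0,T],L^2)\cap L^2([0,T],H^1)$ be a real solution with $u(0)\ne0$. For $t>0$, it is continuous, and it is smooth in $t$ with values in $H^2(\Omega)$. Fix a nonempty open set $U\subset\Omega$. Unless stated otherwise, constants depend only on $\Omega,U,M,s,T$.

THEOREM 2.1. *Assume (2.1) with $1\le s<2$, and let $\gamma=\min\{1/12,(2-s)/4\}$. There exist $c,C>0$ such that, for every $\Lambda\ge1$,*

$$\Big|\Big\{t\in(0,T]:\ q_D(t)\ge\Lambda\ \text{ and }\ \mathcal H^{n-1}(Z_t\cap U)<c\sqrt{q_D(t)}\Big\}\Big|\le C\Lambda^{-\gamma}.$$

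For the next two statements, fix $\tau\in(0,T]$ and set

$$\mathcal N=1+\frac1\tau\int_0^\tau\mathcal H^{n-1}(Z_t\cap U)\,dt.$$

Their constants also depend on $\tau$. As in [KL], the order of vanishing $O_{(x,t)}(u)$ is the largest integer $d$ such that the $L^2$ norm of $u$ on $B(x,r)\times(t-r^2,t)$ is $O(r^{d+(n+2)/2})$ as $r\to0$.

THEOREM 2.2. *Assume (2.1) with $1\le s<2$. For all $t\in[\tau,T]$, $x\in\Omega$, and $r\in(0,1/2]$,*

$$q_D(t)\le C\mathcal N^2,\qquad O_{(x,t)}(u)\le C\mathcal N,\qquad \|u(t)\|_{L^2(\Omega)}\le r^{-C\mathcal N}\|u(t)\|_{L^2(B(x,r))}.$$

THEOREM 2.3. *Assume (2.1) with $1\le s<2$. There is a function $\Gamma\colon[1,\infty)\to[1,\infty)$, depending only on $\Omega,U,M,s,T,\tau$, such that*

$$\mathcal H^{n-1}(Z_t)\le\Gamma(\mathcal N),\qquad t\in[\tau,T].$$

*Suppose in addition that $\Omega=\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$ and that the coefficients extend holomorphically in $x$ to $|\operatorname{Im}x|<1/M$, with the bound $M$. Then we may take $\Gamma(\mathcal N)=C\mathcal N$.*

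The range of $s$ in Theorem 2.1 is optimal.

THEOREM 2.4. *Let $\Omega=\mathbb T^3$, $T=1$, and $U=\{\cos x_1<0\}$. There exists $M$ with the following property. For every large integer $N$, there are coefficients satisfying $A\ge M^{-1}$ and (2.1) with $s=2$, and a solution with $q_D(t)\ge N^2/2$ for all $t$, such that $Z_t\cap U$ is empty on a set of times of measure at least $1/100$.*

REMARK 2.5. (i) The heat flow of $\operatorname{Re}(x_1+ix_2)^N$ on the sphere shows that the power of $q_D$ in Theorem 2.1 and the powers of $\mathcal N$ in Theorem 2.2 are sharp.

(ii) Exceptional times do occur. The caloric function $2+e^{-N^2(t-t_0)}\cos Nx_1$ has no zeros at the time $t_0$, although $q_D(t_0)=N^2/9$.

(iii) Theorems 2.1 and 2.2 apply to $u_t-\Delta u=w\cdot\nabla u+vu$ in a smooth bounded domain with Dirichlet or Neumann conditions. One reflects $u$ to the double of the domain. The double has a Lipschitz metric, and the reflected equation has the form (1.1).

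## 3. A local lower bound at a fixed time

In this section, balls are open and Euclidean, $B_r=B(0,r)$, and $\alpha B$ is the concentric dilate of $B$. We write $r_B$ for the radius and $\|f\|_B=\|f\|_{L^2(B)}$. Given a function $f$ and a measure $\mu$, set

$$D(B)=\log\frac{\|f\|_{2B}}{\|f\|_B},\qquad\theta(B)=\frac{\mu(B)}{r_B^{n-1}}.$$

Under dilations, we rescale $\mu$ so that $\theta$ is unchanged. Consider an operator

$$\mathcal Lf=\operatorname{div}(a\nabla f)+b\cdot\nabla f+hf,\qquad M_1^{-1}\le a=a^{T}\le M_1,\quad|\nabla a|,|b|\le M_1. \tag{3.1}$$

If $f>0$ solves $\mathcal Lf=0$ in $B_{1/2}$, then testing with $\eta^2/f$ gives $\int h\eta^2\le C\int(\eta^2+|\nabla\eta|^2)$ for $\eta\in C_c^\infty(B_{1/2})$. Hence we may fix $\kappa=\kappa(n,M_1)>0$ so that no positive solution exists in $B_{1/2}$ when $h\ge\kappa$.

LEMMA 3.1. *Assume (3.1) and $\kappa\le h\le3\kappa$. Let $f\in H^2(B_{20})$ be real and continuous, with $\|f\|_B>0$ for every ball $B\subset B_{20}$. Let $\mu$ be a finite measure that dominates the restriction of $\mathcal H^{n-1}$ to $\{f=0\}$. Suppose that every $B=B(x,r)$ with $|x|\le1$ and $r\le1$ satisfies*

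$$r^2\|\mathcal Lf\|_B\le\theta(B)^{4/3}\|f\|_{4B} \tag{3.2}$$

*and*

$$D(B(x,\rho))\le K\Big(1+\theta(4B)^3+\log\frac{\|f\|_{16B}}{\|f\|_B}\Big),\qquad0<\rho\le\frac r2. \tag{3.3}$$

*Then $\mu(B_1)\ge\epsilon_0$, where $\epsilon_0>0$ depends only on $n,M_1,K$.*

Call $B$ *admissible* if $4B\subset B_1$. We first treat balls on which $f$ has bounded growth.

LEMMA 3.2. *There exist $D_0$ and a positive function $\epsilon(\cdot)$, depending only on $n$ and $M_1$, such that the following holds under the assumptions of Lemma 3.1. Let $B$ be admissible with $\|f\|_{(7/2)B}\le e^H\|f\|_B$. If $D(B)>D_0$, or if $B=B_{1/4}$, then $\theta(4B)\ge\epsilon(H)$.*

PROOF OF LEMMA 3.2. Suppose that there is a sequence of such configurations with $H$ fixed and $\theta(4B)\to0$. Rescale $B$ to $B_1$, which preserves (3.1) and $|h|\le3\kappa$, and normalize $\|f_j\|_{B_1}=1$.

By (3.2), applied to balls of radius $1/10$, we have $\mathcal L_jf_j\to0$ in $L^2(B_3)$. By interior $H^2$ estimates, a subsequence converges in $H^1_{\rm loc}(B_3)$ to some $f$ with $\|f\|_{B_1}=1$. We may also assume that $a_j$ converges uniformly and that $b_j,h_j$ converge weak-$*$. Then $\mathcal Lf=0$ for the limiting operator.

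The perimeter of $\{f_j>0\}$ in $B_3$ is at most $\mathcal H^{n-1}(\{f_j=0\}\cap B_3)$, which tends to zero. By the relative isoperimetric inequality, $f$ has one sign.

The elliptic Harnack inequality now shows that $f$ has no zeros in $B_3$ and that $\log(\|f\|_{B_2}/\|f\|_{B_1})\le D_0-1$, for a suitable $D_0=D_0(n,M_1)$. This is a contradiction if $D(B)>D_0$ along the sequence. If $B=B_{1/4}$ along the sequence, it contradicts the choice of $\kappa$. $\square$

Large growth is excluded by the following rigidity statement.

LEMMA 3.3. *Let $\mu$ be a finite measure and $\phi$ a real valued function on the balls $B\Subset B_4$. Write $\phi(x,r)=\phi(B(x,r))$ and $d(x,r)=\phi(x,2r)-\phi(x,r)$. Assume that*

*(a) $\phi(B)\le\max_i\phi(B^i)$ whenever finitely many balls $B^i$ cover $B$;*

*(b) $d(x,r)\le\big(r^{1-n}\mu(\bar B(x,4r))\big)^3$ whenever $B(x,4r)\Subset B_4$;*

*(c) $d(x,\rho)\le K(\phi(x,16r)-\phi(x,r))$ whenever $\rho\le r/2$ and $B(x,16r)\Subset B_4$.*

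*Then $\phi$ is constant.*

PROOF OF LEMMA 3.3. By (a), $\phi$ is monotone under inclusion. The function $\psi(x)=\lim_{r\to0}\phi(x,r)\in[-\infty,\infty)$ is upper semicontinuous, and (a) with compactness gives

$$\sup_B\psi\le\phi(B)\le\max_{\bar B}\psi. \tag{3.4}$$

Let $\mu^*(x)=\sup_{r>0}r^{-n}\mu(\bar B(x,r))$. Summing (b) over dyadic radii, we get for small $r$

$$\phi(x,r)\le\psi(x)+C(r\mu^*(x))^3\qquad\text{if }\mu^*(x)<\infty. \tag{3.5}$$

In particular, $\psi$ is finite almost everywhere.

*Step 1: $\psi$ is constant almost everywhere.* Fix a coordinate direction and apply the maximal theorem to the projection of $\mu$ along it. For almost every line $\ell$ in this direction, the closed $r$-neighborhood of $\ell$ has $\mu$-measure at most $C_\ell r^{n-1}$ for all $r$. Almost every such line that meets $B_4$ also contains a point $x\in B_4$ where $\psi$ is finite.

Let $y\in\ell\cap B_4$. Divide $[x,y]$ into segments of a small equal length $r$, with endpoints $x_i$, and put $d_i=d(x_i,r)$. The constants in this step may depend on $x,y,\phi,\mu$, but not on $r$. Since $B(x_{i\pm1},r)\subset B(x_i,2r)$, we have

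$$|\phi(x_j,r)-\phi(x,r)|\le\sum_id_i\qquad\text{for every }j. \tag{3.6}$$

The balls $\bar B(x_i,4r)$ have bounded overlap, so (b) gives $\sum_id_i^{1/3}\le C$. Hence $\sum_id_i\le C$, and (3.6) yields $\phi(x_i,r)\ge\psi(x)-C$.

On the other hand, $\phi$ is bounded above on the balls contained in a fixed neighborhood of $[x,y]$. Apply (c) at $x_i$, with $\rho=r$ and with the radii $2\cdot16^lr$, $l=0,1,\dots$, up to a fixed small size. The right-hand sides telescope, and thus $d_i\le C/\log(1/r)$. Consequently,

$$\sum_id_i\le\Big(\max_id_i\Big)^{2/3}\sum_id_i^{1/3}\to0\qquad\text{as }r\to0.$$

By (3.6), $\psi(y)=\psi(x)$. So $\psi$ is constant on almost every line in each coordinate direction, and Fubini's theorem gives the claim. Subtracting a constant from $\phi$, we assume that $\psi=0$ almost everywhere.

*Step 2: $\psi\le0$ everywhere.* We use an iteration of Domar's type [Do]. Suppose that $\psi(y_0)=2\eta>0$, and fix $R$ with $\bar B(y_0,2R)\subset B_4$.

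Let $r$ be small, and let $y\in\bar B(y_0,R)$ satisfy $\psi(y)\ge2\eta$. By the weak type maximal inequality, there is $x\in B(y,r)$ with $\psi(x)=0$ and $\mu^*(x)\le Cr^{-n}$. By (3.5) and (3.4),

$$\phi(x,r^{n+1})\le Cr^3\le\eta,\qquad\phi(x,r)\ge\psi(y)\ge2\eta.$$

Hence $d(x,\rho)\ge c\eta/\log(1/r)$ for some $\rho\le r/2$. By (c), $\phi(x,16r)\ge\psi(y)+c\eta/\log(1/r)$. By (3.4), there is a point $y'$ with

$$|y'-y|\le17r,\qquad\psi(y')\ge\psi(y)+\frac{c\eta}{\log(1/r)}.$$

Starting at $y_0$, we can repeat this $\lfloor R/(17r)\rfloor$ times. Therefore $\sup_{\bar B(y_0,R)}\psi\ge c\eta R/(r\log(1/r))$, which is impossible as $r\to0$.

Steps 1 and 2, together with (3.4), give $\phi=0$. $\square$

PROOF OF LEMMA 3.1. We start with a chain estimate. If $B'\Subset4B$, there are $\alpha,C>0$, depending only on $n$ and the relative position and size of the two balls, such that

$$\Big|\log\frac{\|f\|_{B'}}{\|f\|_B}\Big|\le C+C\sup\{D(B''):r_{B''}=\alpha r_B,\ 4B''\subset4B\}. \tag{3.7}$$

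Indeed, for small $\alpha$, each of $B$ and $B'$ contains one such $B''$ and is covered by boundedly many of them. Any two of these small balls are joined by a chain of bounded length in which each lies in the double of its neighbors.

Define

$$S=\sup\Big\{\frac{D(B)}{\theta(4B)^3}:B\text{ admissible},\ D(B)>D_0\Big\},$$

with $\sup\emptyset=0$. For a fixed $f$, (3.3) with $r=1$ shows that $D$ is bounded on admissible balls. Thus $S<\infty$ by (3.7) and Lemma 3.2, and

$$D(B)\le D_0+S\,\theta(4B)^3\qquad\text{for every admissible }B. \tag{3.8}$$

We claim that $S\le C(n,M_1,K)$. Otherwise, take a sequence of configurations with $S_j\to\infty$. In each, choose a ball from the definition of $S_j$ for which the quotient is at least $S_j/2$, and rescale it to $B_1$. Put $E_j=S_j\theta_j(B_4)^3$, and let $\hat\mu_j$ be the restriction of $\mu_j$ to $B_4$, normalized to have mass one. Then $D_j(B_1)>D_0$ and $D_j(B_1)\ge E_j/2$. Also, by (3.8),

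$$D_j(B(x,r))\le D_0+E_j\big(r^{1-n}\hat\mu_j(B(x,4r))\big)^3\qquad\text{if }B(x,4r)\subset B_4. \tag{3.9}$$

If $E_j$ is bounded along a subsequence, then $\theta_j(B_4)\to0$ along it, while (3.7) and (3.9) bound $\|f_j\|_{B_{7/2}}/\|f_j\|_{B_1}$. This contradicts Lemma 3.2. Hence $E_j\to\infty$.

By (3.7) and (3.9), the sequence

$$\phi_j(B)=\frac1{E_j}\log\frac{\|f_j\|_B}{\|f_j\|_{B_1}}$$

is bounded for each $B\Subset B_4$. Along a fixed free ultrafilter, let $\phi(B)=\lim\phi_j(B)$, and let $\hat\mu$ be the weak-$*$ limit of $\hat\mu_j$ on $\bar B_4$.

We check the assumptions of Lemma 3.3 for $\phi$ and $\hat\mu$. Property (a) holds because $E_j\to\infty$, and (b) follows from (3.9). Property (c) follows by dividing (3.3) by $E_j$, since $\theta_j(4B)^3\le C_BE_j/S_j=o(E_j)$ for each fixed $B$ with $4B\subset B_4$. So $\phi$ is constant. But $\phi(B_1)=0$ and $\phi(B_2)\ge1/2$. This contradiction proves the claim.

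Finally, suppose that $\mu(B_1)\le1$. Then (3.7) and (3.8) give $\|f\|_{B_{7/8}}\le C\|f\|_{B_{1/4}}$, and Lemma 3.2 with $B=B_{1/4}$ yields $\mu(B_1)\ge\epsilon_0$. $\square$

## 4. Proof of the lower bound for the nodal set

Increasing $s$ if necessary, we assume that $5/3\le s<2$. Write $\|\cdot\|$ for the norm in $L^2(\Omega)$, and let

$$L=-\operatorname{div}(A\nabla\,\cdot\,),\qquad F=w\cdot\nabla+v,\qquad\lambda(t)=\frac{(Lu,u)}{\|u\|^2}.$$

Thus $\lambda$ is comparable to $q_D$. The classical computation [BT] gives

$$\lambda'\|u\|^2=(L'u,u)-2\|(L-\lambda)u\|^2+2((L-\lambda)u,Fu)\le C_0(1+\lambda)\|u\|^2.$$

Therefore

$$m(t)=e^{-C_0t}(1+\lambda(t))\quad\text{is nonincreasing}, \tag{4.1}$$

and the energy identity gives

$$\big|(\log\|u\|)'+\lambda\big|\le C(1+\sqrt\lambda). \tag{4.2}$$

In particular, $u(t)\ne0$ for all $t\in[0,T]$.

The only unique continuation result needed in this section is [EFV, Theorem 2], which we state with time reversed. Let $a$ be symmetric, uniformly elliptic, and Lipschitz in the parabolic distance. Suppose that $|g_t-\operatorname{div}(a\nabla g)|\le M'(|g|+|\nabla g|)$ in $Q=B_4\times[-16,0]$. Then

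$$\int_{B_{2\rho}}g(x,0)^2\,dx\le(C\Theta)^C\int_{B_\rho}g(x,0)^2\,dx,\quad0<\rho\le\frac12,\qquad\Theta=\frac{\int_Qg^2}{\int_{B_1}g(x,0)^2\,dx}. \tag{4.3}$$

Here $C$ depends only on the dimension, on $M'$, and on the bounds for $a$.

LEMMA 4.1. *Let $N\ge1$ and $1/N<t\le T$, and assume that $\lambda\le N^2$ on $[t-1/N,t]$. Then*

$$\|u(t)\|_{L^2(B(x,r))}\ge r^{CN}\|u(t)\|,\qquad x\in\Omega,\quad0<r\le1/2.$$

PROOF OF LEMMA 4.1. Normalize $\|u(t)\|=1$. By (4.2), $\|u\|\le e^{CN}$ on $[t-1/N,t]$. Fix $R\le1/2$ with $5R$ smaller than the injectivity radius, and use normal coordinates $\xi$ centered at $x$.

We add a variable in order to discard the earlier times. Let $G(y,\sigma)=\sigma^{-1/2}e^{-(y-5R)^2/(4\sigma)}$ for $\sigma>0$, and $G=0$ for $\sigma\le0$. For $|y|\le4R$, this is a bounded solution of the heat equation, and $G(y,1/N)\ge e^{-CN}$. The function

$$g(\xi,y,t')=u(\xi,t')\,G(y,t'-t+1/N),$$

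taken to be zero for $t'\le t-1/N$, solves an equation of the same type in $n+1$ space variables. The coefficients are frozen in time for $t'<0$.

Suppose that $\|u(t)\|_{L^2(B(x,R/2))}\ge e^{-KN}$. Applying (4.3) to $g$ at the scale $R$, we have $\Theta\le e^{C(K+1)N}$. Iterating over dyadic radii gives

$$\|u(t)\|_{L^2(B(x,r))}\ge r^{C(K+1)N},\qquad0<r\le1/2.$$

Taking $r=R/4$, we see that the supposition then holds at every point within the distance $R/4$ of $x$, with $C(K+1)$ in place of $K$. It holds at some point with $K=C$, because boundedly many balls cover $\Omega$. By connectedness, it holds everywhere after boundedly many steps. $\square$

Let $N$ be a large power of $2$. By (4.1), the set

$$T_N=\{t\in(0,T]:N^2\le m(t)<4N^2\}$$

is an interval. On it, $\lambda$ is comparable to $N^2$ and has total variation at most $CN^2$. Partition the time axis into intervals $I$ of length $\delta=N^{-2/3}$. Call $I$ *good* if $5I\subset T_N$ and the oscillation of $\lambda$ on $5I$ is at most $N^{5/3}$. At most $CN^{1/3}$ intervals meeting $T_N$ are not good, so

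$$\Big|T_N\setminus\bigcup_{I\text{ good}}I\Big|\le CN^{-1/3}. \tag{4.4}$$

Fix a good interval $I$ with midpoint $t_0$, and set

$$\lambda_0=\lambda(t_0),\qquad z(t)=e^{\lambda_0(t-t_0)}\frac{u(t)}{\|u(t_0)\|}.$$

By (4.2),

$$e^{-CN}\le\|z(t)\|\le e^{CN},\qquad t\in5I. \tag{4.5}$$

LEMMA 4.2. *For every integer $k\ge N$ and every $t\in3I$, we have $\|\partial_t^kz(t)\|\le(Ck^s)^k$.*

PROOF OF LEMMA 4.2. Let $P=L-\lambda_0$, so that $(\partial_t+P-F)z=0$. Ellipticity gives

$$\|g\|_{H^1}^2\le C(\|Pg\|\,\|g\|+N^2\|g\|^2),\qquad\|g\|_{H^2}\le C(\|Pg\|+N^2\|g\|). \tag{4.6}$$

Write $|\cdot|_J$ for the norm in $L^2(\Omega\times J)$. If $g$ has compact support in time in $J\subset5I$, then the symmetry of $P$ gives

$$|g_t|_J^2+|Pg|_J^2=|g_t+Pg|_J^2+\int_J(L'g,g)\,dt.$$

Both $|(L'g,g)|$ and $\|Fg\|^2$ are at most $C\|g\|_{H^1}^2$. By (4.6) and absorption,

$$|g_t|_J+|Pg|_J\le C|(\partial_t+P-F)g|_J+CN|g|_J. \tag{4.7}$$

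The derivative $z_j=\partial_t^jz$ satisfies

$$(\partial_t+P-F)z_j=-\sum_{i=1}^j\binom ji\big(L^{(i)}-F^{(i)}\big)z_{j-i},$$

and $L^{(i)}-F^{(i)}$ maps $H^2$ to $L^2$ with norm at most $CM^ii!^s$.

Choose concentric intervals $5I=I_0\supset\dots\supset I_{k+1}=3I$ with equal gaps. Let $H=|z|_{5I}$ and $R=C_1k^s$, where $C_1\ge2M+1$ is to be chosen. We prove by induction that

$$|z_j|_{I_j}+|Pz_{j-1}|_{I_j}\le HR^j,\qquad0\le j\le k+1, \tag{4.8}$$

where $z_{-1}=0$. The case $j=0$ is the definition of $H$. Assume (4.8) up to some $j\le k$. Apply (4.7) to $\chi z_j$, where $\chi$ is supported in $I_j$, equals $1$ on $I_{j+1}$, and has $|\chi'|\le Ck/\delta$. Using (4.6), we obtain

$$|z_{j+1}|_{I_{j+1}}+|Pz_j|_{I_{j+1}}\le CHR^j\Big(\frac k\delta+N+(R+N^2)\sum_{i=1}^j\binom ji\frac{M^ii!^s}{R^i}\Big).$$

The sum is at most

$$\sum_{i=1}^k\Big(\frac{Mk\,i^{s-1}}R\Big)^i\le\frac{Mk}R\sum_{i\ge1}i\,2^{1-i}=\frac{4Mk}R.$$

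Since $k\ge N$ and $s\ge5/3$, the expression in parentheses is at most $C(k^{5/3}+k+k^{3-s})\le Ck^s$, with $C$ independent of $C_1$. A large $C_1$ closes the induction.

Finally, $\sup_{3I}\|z_k\|\le C(\delta^{-1/2}|z_k|_{3I}+|z_{k+1}|_{3I})$, and $H\le e^{CN}\le C^k$ by (4.5). $\square$

The next lemma is a vector valued form of the classical estimate for logarithmic derivatives; cf. [MF].

LEMMA 4.3. *Let $p$ be a polynomial of degree at most $k$ with values in a complex Hilbert space, and let $\alpha>0$. For all real $t$ outside a set of measure at most $Ck/\alpha$,*

$$\|p(t+\zeta)\|\le7e^{\alpha^2|\zeta|^2}\|p(t)\|,\qquad\zeta\in\mathbb C, \tag{4.9}$$

*and hence $\|p'(t)\|\le7e\alpha\|p(t)\|$. The constant $C$ is absolute.*

PROOF OF LEMMA 4.3. First let $p\ne0$ be scalar, with zeros $\zeta_j$. The real part of $\sum_j(t-\zeta_j)^{-1}$ is a constant multiple of the Hilbert transform of a sum of at most $k$ Poisson kernels and unit point masses. Its imaginary part has $L^1$ norm at most $\pi k$. By the weak type $(1,1)$ inequality, $|\sum_j(t-\zeta_j)^{-1}|\le\alpha$ outside a set of measure $Ck/\alpha$.

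By the maximal theorem, outside another such set, each interval $[t-\rho,t+\rho]$ contains at most $\alpha\rho/2$ of the points $\operatorname{Re}\zeta_j$. The $j$-th nearest zero is then at distance at least $2j/\alpha$, so $\sum_j|t-\zeta_j|^{-2}\le\alpha^2$. Since $\log|1+\omega|\le\operatorname{Re}\omega+|\omega|^2/2$, we get

$$|p(t+\zeta)|\le e^{\alpha|\zeta|+\alpha^2|\zeta|^2/2}|p(t)|\le e^{1/2+\alpha^2|\zeta|^2}|p(t)|. \tag{4.10}$$

In general, let $\xi$ be a standard complex Gaussian vector in the span of the coefficients of $p$, and put $p_\xi=(p,\xi)$. Suppose that (4.9) fails at $t$ for some $\zeta$. With probability at least $e^{-1/4}-e^{-4}>3/4$, we have both $|p_\xi(t+\zeta)|\ge\|p(t+\zeta)\|/2$ and $|p_\xi(t)|\le2\|p(t)\|$. Since $7/4>e^{1/2}$, the polynomial $p_\xi$ then violates (4.10) at $t$. Fubini's theorem gives the bound on the exceptional set. The estimate for $p'$ is Cauchy's inequality on $|\zeta|=1/\alpha$. $\square$

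Now fix a coordinate chart in $U$ whose image contains $\bar B_2$, and use the notation of Section 3 in it. There,

$$z_t=\operatorname{div}(a\nabla z)+b\cdot\nabla z+(v+\lambda_0)z, \tag{4.11}$$

where $a,b$ satisfy (3.1) for some $M_1$ independent of $N$, and $a$ is uniformly Lipschitz in time. With $\kappa=\kappa(n,M_1)$ as in Section 3, let

$$r_0=(2\kappa/\lambda_0)^{1/2}.$$

This radius is comparable to $1/N$, and $\kappa\le r_0^2(v+\lambda_0)\le3\kappa$ for large $N$.

For $t\in I$ and a ball $B\subset B_2$ with $r_B\le12r_0$, let $V_B(t)$ be the least $V\ge0$ such that

$$\|z_t(t)\|_B\le V\|z(t)\|_B,\qquad\|z(t-\sigma)\|_B\le15e^{V^2\sigma^2}\|z(t)\|_B\quad\text{for }0\le\sigma\le r_B^2. \tag{4.12}$$

LEMMA 4.4. *For every such ball,*

$$\frac1{|I|}\int_IV_B(t)^{3/4}\,dt\le C\Big(N\log\frac1{r_B}\Big)^{3s/4}.$$

PROOF OF LEMMA 4.4. By Lemma 4.1 and (4.5), there is an integer $k$ with $N\le k\le CN\log(1/r_B)$ such that $\|z(t)\|_B\ge e^{-k}$ on $I$.

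Let $\ell=c_1k^{1-s}$, where $c_1$ is a small constant. Then $\ell\le\delta$, and $r_B^2\le\ell/2$ for large $N$. Split $I$ into intervals $J$ with lengths between $\ell/2$ and $\ell$. Let $p$ be the Taylor polynomial of $z$ in time, of degree $k-1$, at the midpoint of $J$. By Lemma 4.2, on $3J$ we have

$$\|z-p\|_B+\|z_t-p'\|_B\le C\Big(1+\frac k\ell\Big)\frac{(2\ell Ck^s)^k}{k!}\le e^{-k},$$

provided that $c_1$ is small and $N$ is large.

Apply Lemma 4.3 in $L^2(B)$ with $\alpha\ge1$. If $t\in J$ is not exceptional, then $\|p(t)\|_B\le2\|z(t)\|_B$ shows that (4.12) holds with $V=40\alpha$. Summing over $J$ gives

$$|\{t\in I:V_B(t)>40\alpha\}|\le\frac{Ck}\alpha\,\frac{|I|}\ell\le\frac{Ck^s}\alpha|I|.$$

The lemma follows by integrating this distribution bound. $\square$

PROOF OF THEOREM 2.1. Let $\mathcal B$ be the family of balls $B(y,\rho)$ such that $\rho\le12r_0$ is an integer power of $2$ and $y\in B_{3/2}\cap(\rho/(4n))\mathbb Z^n$. For $t\in I$, define the defect measure

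$$\nu_t=\sum_{B(y,\rho)\in\mathcal B}\rho^{n-1}\big(\rho^2V_{B(y,\rho)}(t)\big)^{3/4}\,\delta_y,$$

where $\delta_y$ is the unit mass at $y$. There are at most $C\rho^{-n}$ balls of radius $\rho$ in $\mathcal B$. By Lemma 4.4,

$$\frac1{|I|}\int_I\nu_t(\mathbb R^n)\,dt\le C\sum_\rho\rho^{1/2}\Big(N\log\frac1\rho\Big)^{3s/4}\le CN^{-1/2}(N\log N)^{3s/4}\le CN^{1-(2-s)/2}. \tag{4.13}$$

Fix $t\in I$ for which $\nu_t(\mathbb R^n)$ and $\mathcal H^{n-1}(Z_t\cap U)$ are finite. Let $f=z(t)$, and let $\mu$ be the sum of $\nu_t$ and the Euclidean measure $\mathcal H^{n-1}$ restricted to $Z_t\cap B_2$.

Consider $B=B(x,r)$ with $|x|\le5/4$ and $r\le4r_0$. Choose $B'\in\mathcal B$ with radius $\rho\in[3r/2,3r)$ and center within $\rho/8$ of $x$. Then $B\subset B'\subset4B$, and the center of $B'$ lies in $B$. Hence $\rho^2V_{B'}(t)\le\theta(B)^{4/3}$, and (4.12) gives

$$r^2\|z_t(t)\|_B\le\theta(B)^{4/3}\|f\|_{4B},\qquad\sup_{0\le\sigma\le r^2}\|z(t-\sigma)\|_B\le15e^{\theta(B)^{8/3}}\|f\|_{4B}. \tag{4.14}$$

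Take $\mathcal L$ to be the operator on the right side of (4.11) at the time $t$. The first inequality in (4.14) is then (3.2).

For $r\le r_0$, apply (4.3) to $z$ on $4B\times[t-16r^2,t]$. After rescaling, the coefficients are uniformly bounded, since $r^2\lambda_0\le2\kappa$. The second inequality in (4.14), used for $4B$, gives

$$\Theta\le Ce^{2\theta(4B)^{8/3}}\frac{\|f\|_{16B}^2}{\|f\|_B^2}.$$

This proves (3.3) with $K$ independent of $N$.

We can therefore apply Lemma 3.1 after rescaling $B(x_0,r_0)$ to the unit ball. It yields $\mu(B(x_0,r_0))\ge\epsilon_0r_0^{n-1}$ for every $x_0\in B_1$. Summing over at least $cr_0^{-n}$ disjoint balls, we obtain

$$\mathcal H^{n-1}(Z_t\cap U)+\nu_t(\mathbb R^n)\ge2c_2N$$

with $c_2>0$. This is also true, trivially, when either term is infinite.

By (4.13) and Chebyshev's inequality, $\mathcal H^{n-1}(Z_t\cap U)\ge c_2N$ on $I$, outside a set of measure $CN^{-(2-s)/2}|I|$. Sum over the good intervals and use (4.4). Since $q_D\le CN^2$ on $T_N$, we find that (1.2) holds on $T_N$ outside a set of measure $CN^{-(2-s)/2}$.

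For large $\Lambda$, the set $\{q_D\ge\Lambda\}$ is covered by the intervals $T_N$ with $N\ge c\sqrt\Lambda$. Summing over these powers of $2$ gives the bound $C\Lambda^{-(2-s)/4}$. For bounded $\Lambda$, it suffices to increase $C$. $\square$

## 5. Doubling property and the Sturm type theorem

PROOF OF THEOREM 2.2. Let $\Lambda=\inf_{(0,\tau/2]}q_D$. If $\Lambda$ exceeds a constant depending on $\tau$, the exceptional set in Theorem 2.1 has measure at most $\tau/4$. Then $\mathcal H^{n-1}(Z_t\cap U)\ge c\sqrt\Lambda$ on a subset of $(0,\tau/2)$ of measure at least $\tau/4$. Thus $\Lambda\le C\mathcal N^2$ in every case, and (4.1) gives

$$q_D(t)\le C\mathcal N^2,\qquad t\in[\tau/2,T]. \tag{5.1}$$

Lemma 4.1, with $N$ a large multiple of $\mathcal N$, now gives the observability estimate for $t\ge\tau$.

If $u$ vanishes to order $d$ at $(x,t)$, local boundedness gives $\|u(t)\|_{L^2(B(x,r))}=O(r^{d+n/2})$. Comparing this with the observability estimate as $r\to0$, we get $d\le C\mathcal N$. $\square$

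PROOF OF THEOREM 2.3. We use [HJ, Theorem 1.1]. It applies to a solution in $B_2\times(-4,0]$ of a uniformly parabolic equation with bounded lower order terms and leading coefficients that are Lipschitz in the parabolic distance. It bounds $\mathcal H^{n-1}(Z_0\cap B_1)$ in terms of $n$, the bounds on the coefficients, and a bound for

$$\int_{B_2\times(-4,0)}u^2\,dx\,dt\Big/\int_{B_{3/2}}u(x,0)^2\,dx.$$

For $t\ge\tau$, apply it after rescaling in finitely many coordinate balls of a fixed small radius. By (5.1), (4.2), and Theorem 2.2, each quotient is at most $e^{C\mathcal N^2}$. This proves the first assertion.

For the second, it suffices by (5.1) to show that $\mathcal H^{n-1}(Z_t)\le CN$ under the assumptions of Lemma 4.1. This is the analytic argument of [DF, Li], for which we use the parameter trick of [An2].

Normalize $\|u(t)\|=1$ and put $t_1=t-1/N$. For $\zeta\in\mathbb C^n$ with $|\zeta|<2\rho$, solve

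$$\partial_{t'}g=\operatorname{div}(A^\zeta\nabla g)+(w^\zeta+N\zeta)\cdot\nabla g+v^\zeta g\quad\text{on }[t_1,t],\qquad g(t_1)=u(t_1).$$

The superscript means evaluation at $(x+N(t'-t_1)\zeta,t')$. For a small fixed $\rho$, this problem is uniformly coercive, and its solution depends holomorphically on $\zeta$. The energy inequality $(\|g\|^2)'\le CN^2\|g\|^2$ and (4.2) give $\|g(t)\|\le e^{CN}$.

For real $\zeta$, we have $g(x,t)=u(x+\zeta,t)$. Hence the Fourier coefficients satisfy $\hat g(j,t)=e^{ij\cdot\zeta}\hat u(j,t)$ for complex $\zeta$ as well, and so $|\hat u(j,t)|\le e^{CN-\rho|j|}$. Thus $u(\cdot,t)$ extends holomorphically to $|\operatorname{Im}x|<\rho/2$, with the bound $e^{CN}$. By Lemma 4.1, its supremum on each real ball of a fixed radius is at least $e^{-CN}$.

We now use the following fact from [DF, Section 6]. If $f$ is holomorphic in the complex ball of radius $2$ and is bounded there by $e^\alpha\sup_{B_{1/5}}|f|>0$, with $\alpha\ge1$, then its real zero set in $B_{1/20}$ has measure at most $C\alpha$. Rescaling and covering $\mathbb T^n$ gives $\mathcal H^{n-1}(Z_t)\le CN$. $\square$

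The last bound applies on every good interval of Section 4. In the analytic case, $\mathcal H^{n-1}(Z_t)$ is therefore comparable to $\sqrt{q_D(t)}$ on $\{q_D\ge\Lambda\}$, outside a set of measure $C\Lambda^{-\gamma}$.

## 6. The case $s=2$

The solution is a sum of three modes. The main mode is exponentially small in $U$, where a spatially constant mode periodically overtakes it. A short oscillating pulse then covers the constant mode while it is removed. As in Meshkov's construction [Me], a mode is switched on or off only where another one is much larger.

PROOF OF THEOREM 2.4. Take $x_1\in[0,2\pi)$, and let $\sigma\in[-32,18)$ be congruent to $Nt$ modulo $50$. Define

$$\varphi=e^{-25N(1-\cos x_1)},\qquad P_0=e^{N(\sigma-21)},\qquad\Psi_0=\sigma^{-1/2}e^{-N(2+3\sigma+x_1^2/(4\sigma))}\quad(\sigma>0).$$

Let $A_0=\operatorname{diag}(1,a_0,1)$, where

$$a_0=1+\frac{\varphi''}{N^2\varphi}=1+625\sin^2x_1-\frac{25}N\cos x_1.$$

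After multiplication by $e^{-N^2t}$, each of $\varphi\cos Nx_2$, $P_0$, and $\Psi_0\cos2Nx_3$ locally solves $u_t=\operatorname{div}(A_0\nabla u)$.

Choose $\chi_1(\sigma)$ supported in $[-31,2]$ and equal to $1$ on $[-30,1]$. Choose $\chi_2(\sigma)$ supported in $[1/100,18]$ and equal to $1$ on $[1/50,17]$. We construct them by convolving indicator functions with the uniform probability densities on centered intervals of lengths $c/(N+j^2/N)$, $j\ge1$. These lengths have sum at most $Cc$, so the supports are as required for small $c$. Also, $0\le\chi_i\le1$ and

$$|\partial_t^k\chi_i|\le\big(C(N^2+k^2)\big)^k. \tag{6.1}$$

Fix $\eta\in C_c^\infty(0,2\pi)$, with $0\le\eta\le1$, equal to $1$ where $25(1-\cos x_1)\ge1$. Set

$$\Psi=\chi_2\eta\Psi_0,\qquad z=\varphi\cos Nx_2+\Psi\cos2Nx_3+\chi_1P_0,\qquad u=e^{-N^2t}z.$$

We have $\|\varphi\|^2\ge cN^{-1/2}$, while the last two terms of $z$ are $O(e^{-2N})$. Hence $q_D\ge N^2/2$ for large $N$.

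If $\sigma\in[-1,0]$ and $x\in U$, then $\Psi=0$ and $z\ge e^{-22N}-e^{-25N}>0$. For large $N$, these times fill at least $1/100$ of $[0,1]$.

It remains to find the equation. We have $u_t-\operatorname{div}(A_0\nabla u)=e^{-N^2t}f$, where

$$f=N\chi_1'P_0+\big(N\chi_2'\eta\Psi_0-\chi_2(2\eta'\partial_1\Psi_0+\eta''\Psi_0)\big)\cos2Nx_3.$$

Let $\beta_3=N\chi_1'\eta P_0/\Psi_0$ for $\sigma\in[1,2]$, and $\beta_3=0$ otherwise. Let $\beta_2=(f-\beta_3\Psi)/\varphi$. The operators

$$\mathcal D_2=-\frac{\cos Nx_2}{N^2}\partial_2^2-\frac{\sin Nx_2}N\partial_2,\qquad\mathcal D_3=-\frac{\cos2Nx_3}{4N^2}\partial_3^2-\frac{\sin2Nx_3}{2N}\partial_3$$

satisfy $\mathcal D_2z=\varphi$ and $\mathcal D_3z=\Psi$. Therefore

$$u_t-\operatorname{div}(A_0\nabla u)=\beta_2\mathcal D_2u+\beta_3\mathcal D_3u. \tag{6.2}$$

Each term of $\beta_2$ and $\beta_3$ contains a factor $e^{Ng(x_1,\sigma)}$, where $g$ is independent of $N$ and analytic near the support of the term. In every case $g\le-1$ on that support:

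| Quotient | Support | Upper bound for $g$ |
|---|---|---|
| $P_0/\varphi$ | $\sigma\in[-31,-30]$ | $-51+50$ |
| $P_0/\varphi$ | $\sigma\in[1,2]$, $\eta\ne1$ | $-19+1$ |
| $\Psi_0/\varphi$ | $\sigma\in[1/100,1/50]$ | $-2-\frac{25}2x_1^2+25(1-\cos x_1)\le-2$ |
| $\Psi_0/\varphi$ | $\sigma\in[17,18]$ | $-53+50$ |
| $\Psi_0/\varphi$ | $\sigma\in[1/100,18]$, $\eta\ne1$ | $-2+1$ |
| $P_0/\Psi_0$ | $\sigma\in[1,2]$ | $-19+8+\pi^2$ |

Thus $|e^{Ng}|\le e^{-N/2}$ for $\sigma$ in a fixed complex neighborhood of each support. The remaining factors are the time cutoffs, powers of $N$ and $\sigma$, fixed smooth functions of $x_1$, and $\cos2Nx_3$. Cauchy's estimates, (6.1), and the Leibniz rule give

$$\|\partial_t^k\beta_i\|_{W^{1,\infty}}\le C^{k+1}N^Ce^{-N/2}(N^2+k^2)^k\le C^{k+1}k!^2e^{-N/4},\qquad k\ge0,$$

where we used $N^{2k}\le8^{2k}(2k)!\,e^{N/8}$.

Writing the second order terms on the right side of (6.2) in divergence form, we obtain (1.1) with $v=0$ and a diagonal matrix $A$. For large $N$, we have $A\ge1/2$, and (2.1) holds with $s=2$ and a constant $M$ independent of $N$. $\square$
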